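\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ind}{\downarrow}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\dcl}{\mathrm{dcl}}
\newcommand{\Dp}{\mathrm{Dp}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\TV}{\subseteq_{TV}}
\newcommand{\na}{\subseteq_{na}}
\newcommand{\rest}{{\restriction}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The Main Gap for Uncountable Theories under Weak Diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $V=L$, then the main gap holds for complete first-order theories of every cardinality: either $T$ has $2^\kappa$ models in each $\kappa\geq|T|^{+\omega}$, or every model of $T$ is prime and minimal over a tree of small submodels of bounded depth. The structure half needs only one instance of GCH and weak diamond at one cardinal. We also show in ZFC that the dividing lines for countable theories do not suffice. Finally, we show that c.c.c.\ forcing can move a theory of size $\aleph_1$ across the gap.
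\end{abstract}

\section{Introduction}

Let $I(\kappa,T)$ be the number of models of size $\kappa$ of a complete theory $T$, up to isomorphism. For countable languages this function is governed by Shelah's main gap theorem \cite{Sh}:

\begin{theorem}\label{countable}
Let $T$ be countable. If $T$ is superstable and shallow, with NDOP and NOTOP, then $I(\aleph_\alpha,T)<\beth_{\omega_1}(|\alpha|+\aleph_0)$ for all $\alpha$. Otherwise $I(\kappa,T)=2^\kappa$ for all uncountable $\kappa$.
\end{theorem}

Whether there is such a gap for uncountable theories is an old problem; see \cite[\S4]{Sh702}. The closest results are these.

\begin{itemize}
\item Shelah \cite{Sh}: the gap holds for $\aleph_\varepsilon$-saturated models, in languages of any size.
\item Shelah and Buechler \cite{SB}: models of superstable theories with NDOP have tree decompositions, in languages of any size. This does not say that the tree determines the model.
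\item Chowdhury and Pillay \cite{CP}: an uncountable $T$ has infinitely many models of size $|T|$.
\end{itemize}

For countable $T$, the tree determines the model because NOTOP and the omitting types theorem yield constructible models (see \cite{LU} for a recent treatment). For uncountable $T$ one cannot omit types. Even Lachlan's two-cardinal theorem can fail for superstable $T$, as Newelski showed \cite{New}.

We take our approach from Ulrich's work on atomic models \cite{U}. Ulrich found that in an uncountable language a model can be unique without being constructible, because of a uniformization property. The remedy there was to replace isolation by amalgamation, in a class of models that promise to omit certain types. Weak diamond on every stationary set then turns stationarily many failures of amalgamation into nonisomorphic models. We apply this method to models over independent pairs, and obtain the following.

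\begin{theorem}\label{inL}
Assume $V=L$, and let $T$ be a complete theory of any cardinality. Then either $I(\kappa,T)=2^\kappa$ for all $\kappa\geq|T|^{+\omega}$, or there is an ordinal $\gamma$ such that $I(\aleph_\alpha,T)\leq\beth_\gamma(|\alpha|+|T|)$ for all $\alpha$.
\end{theorem}

So the main gap for all first-order theories is consistent relative to ZFC alone. We do not know whether it is provable in ZFC, and in the first alternative we make no claim about cardinals below $|T|^{+\omega}$. The position of the gap does depend on set theory:

\medskip
\noindent\textbf{Example: Theorem~\ref{example}.} In ZFC there is a shallow superstable theory with NDOP and NOTOP that has $2^\kappa$ models in every $\kappa\geq|T|$. In $L$ there is such a theory of size $\aleph_1$ which has few models in a c.c.c.\ extension.
\medskip

Section~\ref{background} collects the tools and states a sharper form of Theorem~\ref{inL}. Section~\ref{exsec} gives the example. Section~\ref{complsec} constructs the models that replace constructible ones. The two sides of the gap are proved in Sections~\ref{manysec} and~\ref{isosec}.

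\section{Background, and the Main Theorem}\label{background}

\subsection{Weak Diamond}

For regular uncountable $\lambda$, let $\Phi^*(\lambda)$ say that for every stationary $S\subseteq\lambda$ and every $c:\lambda^{<\lambda}\to2$ there is $g:\lambda\to2$ such that, for all $h:\lambda\to\lambda$, the set $\{\delta\in S:c(h\rest\delta)=g(\delta)\}$ is stationary. This is the principle of Devlin and Shelah \cite{DS} on all stationary sets, as used at $\omega_1$ in \cite{U}. It follows from $\diamondsuit(S)$ for all stationary $S$, so it holds in $L$ \cite{J}.

\subsection{Superstable Theories}

Theories may be many-sorted. We work in a monster model $\mathfrak C$ of $T^{eq}$, and models are elementary submodels of $\mathfrak C$. We write $\ind$ for independence. \emph{Rank} means $R^\infty$, and an \emph{a-model} is an $\aleph_\varepsilon$-saturated model.

A \emph{tree} is a sequence of models $(M_\eta)$, indexed by a set of finite sequences closed under initial segments, such that for each $\eta$ with predecessor $\eta^-$,
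\[M_{\eta^-}\subseteq M_\eta\quad\text{and}\quad M_\eta\ind_{M_{\eta^-}}\textstyle\bigcup\{M_\nu:\nu\text{ does not extend }\eta\}.\]
Subtrees are nonempty and closed under initial segments. A \emph{family over $M$} is an indexed collection $F$ of models that contain $M$ and are independent over $M$. We regard it as a tree with root $M$, so $M\subseteq\bigcup F$. When we write $F\cup F'$ for families, we mean that the union is disjoint and is again a family. By stationarity, compatible isomorphisms between the nodes of two trees have an elementary union.

We use three groups of known results. The first is from \cite[Chapters VIII and X]{Sh}.

\begin{theorem}\label{shelah}
\begin{enumerate}
\item Unless $T$ is superstable and shallow with NDOP, $I(\kappa,T)=2^\kappa$ for all $\kappa>2^{|T|}$.
\item Let $T$ be superstable with NDOP, and let $C$ be a-prime over a tree $(C_\eta)$ of a-models. Every nonalgebraic type over $C$ is nonorthogonal to some $C_\eta$. Every a-model properly extending $C$ contains some $c\notin C$ with $c\ind_{C_\eta}C$ for some $\eta$.
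\item If $T$ is also shallow, then regular types have ordinal depths, bounded by $\Dp(T)$. If $\tp(a/M)$ is regular and the model $N\supseteq Ma$ is dominated by $a$ over $M$, then every regular type over $N$ orthogonal to $M$ has smaller depth than $\tp(a/M)$.
\end{enumerate}
\end{theorem}

Write $M\na N$ if every formula $\varphi(x,a)$ over $M$ with a solution in $N\setminus M$ has one in $M\setminus\acl(a)$. The second group is from \cite{SB}; see also \cite[Chapter 8]{P}.

\begin{theorem}\label{sb}
Let $T$ be superstable and let $M\subseteq N$ be models.
\begin{enumerate}
\item If $M\neq N$, then $N$ realizes a regular type over $M$.
\item If $M\na N$ and $M\subseteq B\subseteq N$, then $B$ lies in a model $N'\na N$ dominated by $B$ over $M$.
\item Suppose $M\na N$, $Q$ is a model between them, and $p\in S(Q)$ is regular, realized in $N$, and nonorthogonal to $M$. Then there is $c\in N$ with $c\ind_MQ$ such that $\tp(c/M)$ is regular and nonorthogonal to $p$.
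\end{enumerate}
\end{theorem}

The third group consists of Hrushovski's results on internality and the basic facts on generics; see \cite[Chapters 1 and 7]{P} and \cite[Appendix B]{H}. A \emph{homogeneous space} is a definable set $Y$ with a definable transitive group action. A definable subset is \emph{generic} if finitely many translates of it cover $Y$.

\begin{theorem}\label{groups}
Let $T$ be superstable, let $E=\acl(E)$, and let $D$ be $E$-definable.
\begin{enumerate}
\item If $\tp(x/E)$ is nonorthogonal to a type containing $D$, then some $y\in\dcl(Ex)\setminus E$ lies in an $E$-definable set $Y_0$ internal to $D$.
\item For such $Y_0$, the group of permutations of $Y_0$ induced by $\mathrm{Aut}(\mathfrak C/E\cup D(\mathfrak C))$ is, with its action, a type-definable subgroup of an $E$-definable group acting $E$-definably on $Y_0$.
\item A definable subset of a homogeneous space is generic if and only if it has full rank. For each $\varphi$, the types of full rank have only finitely many restrictions to $\varphi$.
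\end{enumerate}
\end{theorem}

\subsection{Local Atomicity}

A set $B$ is \emph{locally atomic} (l.a.) over $A$ if for each finite $b\in B$ and each $\varphi(x,y)$, some formula of $\tp(b/A)$ implies $\tp_\varphi(b/A)$. For $A\subseteq A'$, write $A\TV A'$ if every formula over $A$ satisfied by a tuple from $A'$ is satisfied by a tuple from $A$. The next two lemmas are standard for stable $T$ (compare \cite[Chapter XII]{Sh}).

\begin{lemma}\label{la}
\begin{enumerate}
\item If $B$ is l.a.\ over $A$ and $C$ is l.a.\ over $AB$, then $BC$ is l.a.\ over $A$.
\item If $A\TV A'$ and $B$ is l.a.\ over $A$, then the same formulas show that $B$ is l.a.\ over $A'$. Hence $\tp(B/A)\vdash\tp(B/A')$ and $B\ind_AA'$.
\item If $A\subseteq A'$, $B\ind_AA'$, and $B$ is l.a.\ over $A'$, then $B$ is l.a.\ over $A$.
\item A set that is l.a.\ over a model is contained in it.
\item If $B$ is l.a.\ over $A$, this is witnessed by $|B|+|T|$ formulas, and they imply $\tp(B/A)$.
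\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\psi(x,b)$ imply $\tp_\varphi(c/AB)$. Let $\chi(z)\in\tp(b/A)$ decide all instances over $A$ of $\forall x(\psi(x,z)\to\pm\varphi(x,y))$, and take $\exists z(\chi\wedge\psi)$. For (2), an instance left undecided over $A'$ would give one over $A$. Part (3) is the open mapping theorem. For (4), take $\varphi$ to be $x=y$. Part (5) is clear.
\end{proof}

\begin{lemma}\label{enlarge}
Let $(M_j)$ be a family over $M$. Let $P\subseteq M$ and $P\subseteq P_j\subseteq M_j$ be models with $P_j\ind_PM$. Then $\bigcup_jP_j\TV\bigcup_jM_j$.
\end{lemma}

\begin{proof}
Suppose $\chi(c_1,\dots,c_k,m)$ holds, where $\chi$ is over $\bigcup P_j$, $c_j\in M_j$ and $m\in M$. We show by induction on $k$ that we can move each $c_j$ into $P_j$ and $m$ into $P$. For $k=0$, use $M\ind_P\bigcup P_j$. In general $\chi(x,c_2,\dots,c_k,m)$ does not fork over $MP_1$, so it is satisfied in every model containing $MP_1$. By compactness some consistent $\psi(x^1,\dots,x^r)$ over $MP_1$ implies $\bigvee_i\chi(x^i,c_2,\dots,c_k,m)$. Apply the induction hypothesis to this statement about $\psi$, and then solve the resulting $\psi$ in $P_1$.
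\end{proof}

\subsection{The Main Theorem}

A \emph{completion} of a tree is a model that contains its union and is l.a.\ over that union. A \emph{copy} of a model $M'\supseteq M$ is a model isomorphic to it over $M$. Our dividing line is the following.

\begin{definition}
Let $F$ be a family over $M$, and let $Q,Q'$ be completions of $F$ containing a set $\partial\supseteq\bigcup F$. They are \emph{equivalent over $\partial$} if both embed over $\partial$ into a single completion of some $F\cup F'$, where $F'$ consists of copies of members of $F$. Say that $T$ has the \emph{copy property at $\mu$} if, for every two-member family $F$ of models of size $\leq\mu$, any two completions of $F$ are equivalent over $\bigcup F$.
\end{definition}

\begin{theorem}\label{main}
Suppose $\theta\geq|T|$, $2^\theta=\theta^+$, and $\Phi^*(\theta^+)$ holds. Then one of the following holds.
\begin{enumerate}
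\item There is $\mu<\beth_\omega(\theta)$ such that $I(\kappa,T)=2^\kappa$ whenever $\kappa=\kappa^\mu>\mu^+$. If $V=L$, this holds for all $\kappa>\mu^+$.
\item $T$ is superstable and shallow with NDOP, and every model is prime and minimal over a well-founded tree of models of size $\leq\theta^+$. For all $\alpha$,
\[I(\aleph_\alpha,T)\leq\beth_{\Dp(T)+2}(|\alpha|+\theta^+).\]
\end{enumerate}
\end{theorem}

Theorem~\ref{inL} is the case $\theta=|T|$.

Here is the outline. If the copy property fails, then realizing or omitting a type in infinitely many variables codes linear orders. If it holds, a rank argument shows that completions are unique whenever the family contains many copies of each member. A given model supplies copies only of small pieces of its nodes. Weak diamond lets us assemble an isomorphism from these small pieces.

\section{Shallow Theories with NDOP and NOTOP that have Many Models}\label{exsec}

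The example is modelled on the third example of \cite{U}, with the Whitehead property in place of uniformization.

Let $A$ be a torsion-free abelian group. Take an infinite set $X$, the structure $Z=(\mathbb Z,+,1)$, and a sort $B_a=X^2\times\mathbb Z$ for each $a\in A$. Put in the language the projections $B_a\to X^2$, the translation action of $Z$ on each $B_a$, and the fiberwise additions $B_a\times_{X^2}B_{a'}\to B_{a+a'}$. Let $T_A$ be the resulting theory.

A model of $T_A$ consists of an infinite set $X$, some $Z\equiv(\mathbb Z,+,1)$, and an extension of abelian groups $0\to Z\to B^{xy}\to A\to0$ for each $(x,y)\in X^2$. All such data give models, since every extension splits over each finitely generated subgroup of $A$.

\begin{theorem}\label{example}
Let $A$ be $\aleph_1$-free. Then $T_A$ is superstable and shallow, with NDOP and NOTOP. If $\Ext(A,\mathbb Z)=0$, then $I(\aleph_\alpha,T_A)\leq|\alpha|+\beth_2$. Otherwise $I(\kappa,T_A)=2^\kappa$ for all $\kappa\geq|T_A|$.
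\end{theorem}

\begin{proof}
Suppose $\Ext(A,\mathbb Z)=0$. In any model $Z/\mathbb Z$ is divisible, so $\Ext(A,Z)=0$. The model is then determined by $|X|$ and $Z$, and $Z$ is the direct sum of a $\mathbb Q$-vector space and a subgroup of $\widehat{\mathbb Z}$. This gives the bound. If $\Ext(A,\mathbb Z)\neq0$, take $Z=\mathbb Z$. The relation ``$B^{xy}$ splits'' can then be any binary relation on $X$.

The theory is interpretable in the disjoint union of $X$ and $Z$, so it is superstable. Each fiber is in definable bijection with $Z$, so every nonalgebraic type is nonorthogonal to a generic type of $X$ or of $Z$. Thus $T_A$ is nonmultidimensional, and hence shallow with NDOP.

Any finitely many sorts belong to $T_{A_0}$ for some finitely generated pure subgroup $A_0$. In a saturated model $Z$ is pure-injective, so splittings over $A_0$ extend to splittings over $A$. Hence automorphisms of the reduct to $T_{A_0}$ extend, and $T_A$ induces no new structure on these sorts. So OTOP for $T_A$ would give OTOP for some $T_{A_0}$. But $T_{A_0}$ is countable and has few models by the first paragraph, contradicting Theorem~\ref{countable}.
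\end{proof}

The group $\mathbb Z^\omega$ is $\aleph_1$-free and has $\Ext(\mathbb Z^\omega,\mathbb Z)\neq0$, which gives the ZFC example. Next, in $L$ take a non-free, strongly $\aleph_1$-free $A$ of size $\aleph_1$. By Shelah's solution of the Whitehead problem, $\Ext(A,\mathbb Z)$ is nonzero in $L$ and zero in any c.c.c.\ extension satisfying $MA+\neg CH$. See \cite{EM} for these facts.

\section{Locally Atomic Models over Trees}\label{complsec}

From now on $T$ is superstable with NDOP. This section is in ZFC.

\begin{theorem}\label{compl}
Let $A$ be the union of a tree $(M_\eta)$, and let $B\supseteq A$ be l.a.\ over $A$.
\begin{enumerate}
\item $B$ is l.a.\ over every $B_0$ with $A\subseteq B_0\subseteq B$.
\item Every model $N\supseteq B$ contains a completion of the tree that contains $B$.
\item Every completion is minimal over $A$, and so has size at most $|A|+|T|$.
\item Every nonalgebraic type over a completion is nonorthogonal to some $M_\eta$.
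\end{enumerate}
\end{theorem}

\begin{proof}
Fix a model $N\supseteq B$. Name each $M_\eta$ by a predicate and take a sufficiently saturated elementary extension of $N$ in this language. The predicates now define a tree $(C_\eta)$ of a-models, because independence over a model is finite satisfiability. Let $A^+$ be its union. Then $\tp(A^+/N)$ is finitely satisfiable in $A$, and $\tp(C_\eta/N)$ is finitely satisfiable in $M_\eta$. In particular $B$ is l.a.\ over $A^+$. Let $C$ be a-prime over $BA^+$.

Suppose $c\in C$ and $c\ind_{C_\eta}A^+$. Then $A^+\TV A^+c$, so $c\ind_{C_\eta}BA^+$. Since $BA^+$ dominates $C$ over $C_\eta$, we get $c\in C_\eta$. Thus
\begin{equation}\label{forks}
\text{every }c\in C\setminus C_\eta\text{ forks with }A^+\text{ over }C_\eta.
\end{equation}
By Theorem~\ref{shelah}(2), $C$ cannot properly extend an a-prime model over $A^+$, so it is one. Hence each nonalgebraic type over $C$ is nonorthogonal to some $C_\eta$. If $B$ is a completion, this gives (4), since $B\ind_{M_\eta}C_\eta$.

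\medskip
\noindent\textbf{Claim.} Let $A^+\subseteq E=\acl(E)\subseteq C$ and $x\in C\setminus E$. Then some $y\in\dcl(Ex)\setminus E$ lies in a homogeneous space over $E$ whose nonempty $E$-definable subsets are all generic.
\medskip

Let $p=\tp(x/E)$. Let $\gamma$ be the least rank of a formula $D$, over any parameters, that belongs to a stationary type $q$ nonorthogonal to $p$. Choose a regular type $r$ nonorthogonal to both $p$ and $q$. By the preceding paragraph we may take $r$ over some $C_\eta$, based on a finite $d\in C_\eta$. After conjugating $q$ and $D$ over $\acl(d)$, we may assume that $D$ is over $C_\eta$.

By (\ref{forks}), each element of $D(C)$ has rank less than $\gamma$ over $E$. So $x\ind_ED(C)$ by the choice of $\gamma$. Types of tuples from $D$ over $C$ are finitely satisfiable in $D(C)$, so $x\ind_ED(\mathfrak C)$.

Take $y$ and $Y_0$ from Theorem~\ref{groups}(1), and let $H$ be the group of permutations in Theorem~\ref{groups}(2). Every realization of $\tp(y/E)$ is independent from $D(\mathfrak C)$ over $E$. By stationarity and stable embeddedness, $H$ is transitive on these realizations. Let $G\supseteq H$ be an $E$-definable group acting on $Y_0$, of least rank. The orbit $Y=Gy$ is $E$-invariant, hence $E$-definable. If $Z\subseteq Y$ is nonempty and $E$-definable, then its stabilizer in $G$ is $E$-definable and contains $H$. So the stabilizer has finite index, and $Z$ is generic. This proves the Claim.

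\medskip
Now let $A\subseteq B_0\subseteq B$ and $x\in C$. Apply the Claim repeatedly over algebraic closures. Each application lowers the rank of $x$, so the process stops. We obtain $x_1,\dots,x_n=x$ in $\acl(B_0A^+x)$ such that each $x_i$ lies in a homogeneous space $Y_i$ over $B_0A^+x_{<i}$, all of whose nonempty subsets definable over $B_0A^+x_{<i}$ are generic. Algebraic parameters are inserted as extra steps, with a finite set regarded as a homogeneous space for its symmetric group.

By Theorem~\ref{groups}(3), each $x_i$ is l.a.\ over $B_0A^+x_{<i}$. So $x$ is l.a.\ over $B_0A^+$. If $x\in B$ then $x\ind_{B_0}A^+$, and Lemma~\ref{la}(3) gives (1). Part (3) follows from (1) and Lemma~\ref{la}(4).

For (2), we may assume from the start that $B$ is a maximal subset of $N$ that is l.a.\ over $A$. Suppose $B$ is not a model. Let $\psi$ be a consistent formula over $B$ with no solution in $B$, of least rank $\beta$. Take $x\in\psi(C)$, and form the sequence above with $B_0=B$.

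Let $Z_n(x_1,\dots,x_n)$ be a true formula over $BA^+$ that says $\psi(x_n)$ and makes each $x_i$ algebraic over $x_n$, with an explicit bound. Going downward, let $Z_{i-1}(x_{<i})$ say that $Y_i$ is a homogeneous space covered by $k_i$ translates of $Y_i\cap Z_i(x_{<i},\cdot)$. For suitable $k_i$ this is true. Since $B\TV BA^+$, we can replace the parameters from $A^+$ by parameters from $B$ while keeping $Z_0$ true.

With the new parameters, choose $b_1,b_2,\dots$ in $B$ satisfying $Z_1,Z_2,\dots$ for as long as possible. We cannot reach $b_n$. So some $B$-definable generic subset $Z$ of a homogeneous space over $B$ has no point in $B$. Each element of $Z$ is algebraic over $B$ and a solution of $\psi$, so $Z$ has rank at most $\beta$. By the choice of $\beta$, every type over $B$ containing $Z$ has rank $\beta$, which is therefore full rank. By Theorem~\ref{groups}(3), any point of $Z(N)$ is l.a.\ over $B$. This contradicts maximality.
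\end{proof}

For a subtree $u$, let $A_u$ be the union of its nodes. A \emph{system} is a sequence $(Q_u:u\in\mathcal U)$, where $\mathcal U$ is a set of subtrees closed under finite intersections, $Q_u$ is a completion of $u$, and $u\subseteq v$ implies $Q_u\subseteq Q_v$. The next lemma says that systems automatically behave like Shelah's stable systems.

\begin{lemma}\label{glue}
We have $A_u\TV A$ for every subtree $u$. For every system:
\begin{enumerate}
\item a formula over $Q_v$ satisfied by tuples $c_j\in Q_{u_j}$ is satisfied by tuples $c_j'\in Q_{u_j\cap v}$;
\item $\bigcup_uQ_u$ is l.a.\ over $A$;
\item elementary maps on $A$ and on the $Q_u$ that respect the inclusions $A_u\subseteq Q_u\subseteq Q_v$ have an elementary union.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\mathcal U=\{u_1,\dots,u_k\}$, listed so that subsets come first. Put $B_j=A\cup Q_{u_1}\cup\dots\cup Q_{u_j}$. Label each coordinate of a tuple from $B_j$ by an index $\eta$ or $u_i$, with $i\leq j$, whose model contains it. Given $v$, the \emph{projection} of $u_i$ is $u_i\cap v$, and that of $\eta$ is its longest initial segment in $v$. We prove the following for all $v\in\mathcal U$.

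\begin{quote}
$(*)_j$ A formula without parameters that holds of a labelled tuple from $B_j$ also holds of a tuple with the projected labels. Coordinates whose label does not change can be kept fixed.
\end{quote}

For $j=0$, take a longest label $\eta\notin v$, move the coordinates with that label into $M_{\eta^-}$ by finite satisfiability, and repeat. This works for any subtree $v$, and gives $A_v\TV A$.

Assume $(*)_{j-1}$. Let $u=u_j$ and $\partial=A_u\cup\bigcup_{w\subsetneq u}Q_w$. Taking $v=u$ gives $\partial\TV B_{j-1}$. By Theorem~\ref{compl}(1), $Q_u$ is l.a.\ over $\partial$. So Lemma~\ref{la}(2) gives the inductive steps for (2) and (3).

For $(*)_j$, suppose $\chi(c,b)$ holds, where $c$ lists the coordinates labelled $u$. Choose $\psi(x,d)\in\tp(c/\partial)$ implying $\chi(x,b)$, and label $d$ by indices inside $u$. Apply $(*)_{j-1}$ to
\[\exists x\,\psi(x,d)\wedge\forall x(\psi(x,d)\to\chi(x,b)).\]
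The new $d$ lies in the model $Q_{u\cap v}$, where we solve $\psi$. If $u\subseteq v$, then $d$ is unchanged and we keep $c$. Finally, (1) follows from $(*)_k$.
\end{proof}

\begin{lemma}\label{regroup}
Let $F$ be a family over $M$.
\begin{enumerate}
\item Partition $F$ into subfamilies, with completions $S_j$. Then $(S_j)$ is a family over $M$. A model containing all the $S_j$ is a completion of $(S_j)$ if and only if it is a completion of $F$.
\item If $Q$ is a completion of $F$ and $X\subseteq Q$, then $X$ lies in a completion, inside $Q$, of a subfamily with at most $|X|+\aleph_0$ members. If $X$ is finite, the subfamily can be taken finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the $S_j$ and $M$ form a system; use Lemma~\ref{glue}, Lemma~\ref{la}(1) and Theorem~\ref{compl}(1). For (2), choose $F_0$ with $X\ind_{\bigcup F_0}\bigcup F$, and use Lemma~\ref{la}(3) and Theorem~\ref{compl}(2).
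\end{proof}

We use Theorem~\ref{compl} and Lemma~\ref{regroup} freely from now on.

\section{Producing Many Models}\label{manysec}

\begin{theorem}\label{many}
Suppose the copy property fails at $\mu\geq|T|$. Then $I(\kappa,T)=2^\kappa$ whenever $\kappa=\kappa^\mu>\mu^+$. If $V=L$, this holds for all $\kappa>\mu^+$.
\end{theorem}

The proof occupies this section. Let $Q_0,Q_1$ be inequivalent completions of $\{M_1,M_2\}$. Given a linear order $X$ colored by $\{1,2\}$, take a family containing, for each $x$ of color $i$, an enumerated copy $a_x$ of $M_i$.

We build a system of enumerated completions $N_s$, for finite $s\subseteq X$, by induction on $|s|$. We require that the type of $(N_t:t\subseteq s)$ depend only on the colored order $s$. If $s=\{x,y\}$, where $x$ has color $1$ and $y$ has color $2$, use a copy of $Q_1$ when $x<y$ and a copy of $Q_0$ when $y<x$. In all other cases Lemma~\ref{glue}(3) determines the type of the union of the proper faces, and we choose a completion containing it once and for all.

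Let $N(X)=\bigcup_sN_s$, a completion of the whole family. By Lemma~\ref{glue}(3), embeddings of colored orders induce elementary embeddings. Each $\mu$-tuple from $N(X)$ is given by an enumerated \emph{support} in $X$, of size at most $\mu$, and one of $2^\mu$ \emph{shapes}, which records the positions of its coordinates in the $N_s$.

Let $\varphi(a,a')$ say that the copy of $\tp(Q_1/M_1M_2)$ over $aa'$ is realized. For $x$ of color $1$ and $y$ of color $2$, inequivalence gives
\[N(X)\models\varphi(a_x,a_y)\iff x<y.\]
Witnesses for $\varphi$ also have supports of size at most $\mu$. So the truth of $\varphi$ on arbitrary tuples depends only on their shapes and on which colored orders of size $\leq\mu$ embed into $X$ over their supports.

Fix a $\mu^+$-saturated dense order $J$ without endpoints, of size $2^\mu$, in which both colors are dense. Fix $j_1<j_2$ in $J$, of colors $1$ and $2$. For a linear order $I$, let $N_I=N(I\times J)$, with the lexicographic order, and let $c_t=(a_{(t,j_1)},a_{(t,j_2)})$. Define
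\[\psi\bigl((a,b),(a',b')\bigr)\ :=\ \varphi(a,b')\wedge\neg\varphi(a',b).\]
This relation is asymmetric and preserved by isomorphisms, and $\psi(c_s,c_t)$ holds exactly when $s<t$.

\medskip
\noindent\textbf{Case A.} $\kappa=\kappa^\mu>\mu^+$.

We use the following special case of \cite[Theorem 3.19]{E59}. Suppose that to each linear order $I$ of size $\kappa$ we attach a structure of size $\kappa$, with an asymmetric relation $\psi$ and elements $(c_t:t\in I)$ ordered by $\psi$ as $I$. Suppose that for each element $b$ there is $Z\subseteq I$ of size $\leq\mu$ such that the truth values of $\psi(b,c_t)$ and $\psi(c_t,b)$ depend only on the position of $t$ relative to $Z$. Then these structures have $2^\kappa$ isomorphism types.

Apply this to the set of $\mu$-tuples of $N_I$, letting $Z$ be the projection to $I$ of the support of $b$. Suppose $s$ and $t$ lie in the same cut $K$ over $Z$. Any $\mu$ points of $K\times J$ can be mapped into $\{t\}\times J$, preserving order and color and sending $(s,j_k)$ to $(t,j_k)$. So the hypothesis holds.

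\medskip
\noindent\textbf{Case B.} $V=L$, $\kappa>\mu^+$, and $\kappa^\mu>\kappa$.

Then $\cf(\kappa)\leq\mu$. We use the familiar coding of stationary sets. Choose increasing regular cardinals $\chi_i>\mu^+$ cofinal in $\kappa$, for $i<\cf(\kappa)$, and put $\nu_i=\chi_i^+$. By \cite{J} there are nonreflecting stationary sets $E_i\subseteq\nu_i$ consisting of ordinals of cofinality $\mu^+$.

Fix $0<1$ in $J$. For $\delta\in E_i$, let $x_\delta:\nu_i\to\{0,1\}$ be the characteristic function of a cofinal subset of $\delta$ of order type $\mu^+$. For $S\subseteq E_i$, let $I_i(S)$ consist of the $x_\delta$ with $\delta\in S$, together with all functions $\nu_i\to J$ that are nonzero in at most $\mu$ places. Order it lexicographically.

This order is $\mu^+$-saturated. Given sets $U<U'$ of size $\leq\mu$, build $z$ coordinate by coordinate, considering only the members that agree with $z$ so far. If a member of $U$ and a member of $U'$ share the next value, take that value. Otherwise take a separating value and continue with zeros. The process stops before $\nu_i$. Two distinct members of $I_i(S)$ have at most $\mu$ nonzero values before they first differ, so $z\in I_i(S)$.

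Let $I=\sum_iI_i(S_i)$ and $I'=\sum_iI_i(S_i')$. By saturation, $\psi$ in $N_{I'}$ depends only on shapes, on the colored order of the supports, and on the summands in which the points lie. We show that if $S=S_i\setminus S_i'$ is stationary for some $i$, then $N_I\not\cong N_{I'}$. This gives $\prod_i2^{\nu_i}=2^\kappa$ models.

Suppose $f:N_I\cong N_{I'}$. Take a continuous $\in$-chain $(H_\delta:\delta<\nu_i)$ of elementary submodels of a large fragment of the universe. Let them have size $\chi_i$, contain the data, include $\chi_i$, and satisfy $[H_\delta]^{\mu}\subseteq H_{\delta+1}$. Consider only those $\delta\in S$ with $H_\delta\cap\nu_i=\delta$. Each such $H_\delta$ is closed under $\mu$-sequences.

We claim that, for all but nonstationarily many of these $\delta$, each $y\in I'\setminus H_\delta$ is nonzero somewhere outside $H_\delta$. A counterexample must be some $x_\epsilon$ in a summand $j\geq i$, with $\epsilon\notin H_\delta$ and $H_\delta$ cofinal in $\epsilon$. If $j=i$, then $\epsilon=\delta\in S_i'$, which is false. If $j>i$, let $\epsilon^*=\min(H_\delta\setminus\epsilon)$. Were there stationarily many counterexamples, Fodor's lemma would make $j$ and $\epsilon^*$ constant on a stationary set. The map $\delta\mapsto\sup(H_\delta\cap\epsilon^*)$ would then be increasing and continuous, and $E_j$ would reflect at its supremum. This proves the claim.

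For such $\delta$ and $y$, let $\xi\notin H_\delta$ be least with $y(\xi)\neq0$. Let $y^-\in H_\delta$ agree with $y$ below $\xi$ and vanish elsewhere, and let $\xi^*=\min(H_\delta\setminus\xi)$. Any $z\in H_\delta$ in the same summand vanishes on $[\xi,\xi^*)$. So to compare $z$ with $y$, we compare $z$ with $y^-$ below $\xi^*$, and break a tie by comparing $0$ with $y(\xi)$.

Record these data for all points in the support of $f(c_{x_\delta})$, recording a point itself if it lies in $H_\delta$. Record also the shape, the colored order and the summands. The record belongs to $H_\delta$, so by Fodor's lemma it is the same for some $\delta<\delta'$. Hence $t<x_\delta\iff t<x_{\delta'}$ for all $t\in I\cap H_\delta$. But $x_\delta$ and $x_{\delta'}$ first differ below $\delta$, so some $t\in H_\delta$ lies between them. This contradiction proves Theorem~\ref{many}.

\section{Producing Isomorphisms}\label{isosec}

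\subsection{Setup}

Fix $\theta\geq|T|$. In this section $\mu$ ranges over cardinals with $\theta\leq\mu<\beth_\omega(\theta)$, and we assume the copy property at every such $\mu$. No set-theoretic hypothesis is used before Section~\ref{diamondsec}.

A family has \emph{size} $\leq\mu$ if it has at most $\mu$ members, each of size $\leq\mu$. A family is \emph{$\mu$-full for $\mathcal P$} if it consists of $\mu$ copies of each member of $\mathcal P$.

Suppose $F$ has size $\leq\mu$, and a completion $R$ of $F\cup F'$ witnesses that $Q$ and $Q'$ are equivalent. We can take $F'$ of size $\leq\mu$, and after an automorphism we can take $Q'\subseteq R$. Since $\{Q'\}\cup F'$ is a family, a further automorphism over $Q'$ moves $F'$ into any prescribed $F^*$ that is $\mu$-full for $F$ and forms a family with $F$. We call this \emph{placing the copies in $F^*$}.

\begin{lemma}\label{finite}
Any two completions $Q,Q'$ of a finite family $F$ of size $\leq\mu$ are equivalent over $\bigcup F$.
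\end{lemma}

\begin{proof}
We use induction on the number of members. With at most one member the completion is unique. Write $F=F_0\cup\{M_n\}$, and take completions $S\subseteq Q$ and $S'\subseteq Q'$ of $F_0$. They embed over $\bigcup F_0$ into a completion $S^*$ of some $F_0\cup F_1$ of size $\leq\mu$. We may take $S^*\ind_MM_n$. Moving $Q$ and $Q'$ separately over $\bigcup F$, we may assume $S,S'\subseteq S^*$.

Now $S,Q,S^*$ form a system, so $Q$ extends to a completion of $\{S^*,M_n\}$. The same holds for $Q'$. Apply the copy property to these two completions. Each copy of $S^*$ is a completion of a family of copies of members of $F$, so Lemma~\ref{regroup}(1) finishes the proof.
\end{proof}

\subsection{Spare Copies}

The next lemma replaces the omitting types theorem.

\begin{lemma}\label{descent}
Let $\mathcal P$ be a set of at most $\mu$ extensions of $M$, each of size $\leq\mu$. Let $G$ be a family over $M$ of size $\leq\mu$, each member of which is a completion of a family of copies from $\mathcal P$. Suppose a model $N$ contains $G\cup F^*$, where $F^*$ is $\mu$-full for $\mathcal P$. Then every completion $Q$ of $G$ embeds into $N$ over $\bigcup G$.
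\end{lemma}

\begin{proof}
Split $F^*$ into $\mu$-full families $F^*_\alpha$, for $\alpha<\mu$. For $\alpha\leq\mu$ we construct:
\begin{itemize}
\item a subfamily $U_\alpha\subseteq\bigcup_{\beta<\alpha}F^*_\beta$;
\item a family $G_\alpha$, obtained by partitioning $G\cup U_\alpha$ and choosing a completion in $N$ of each class;
\item an extension $p_\alpha$ of $\tp(Q/\bigcup G)$ to $E_\alpha=\bigcup G_\alpha$, whose realizations are l.a.\ over $E_\alpha$.
\end{itemize}
The sets $U_\alpha$, the classes, their completions and the types all increase with $\alpha$. Start with $G_0=G$, and take unions at limits. If $Q'$ realizes $p_\delta$ for a limit $\delta$, then each $Q'E_\alpha$ with $\alpha<\delta$ is l.a.\ over $\bigcup(G\cup U_\alpha)$, hence over $\bigcup(G\cup U_\delta)$. So $Q'$ is l.a.\ over $E_\delta$ by Theorem~\ref{compl}(1).

At each successor step we treat one element of $Q$, and we arrange to treat every element infinitely often. Let $Q'$ realize $p_\alpha$, let $Q^+\supseteq Q'$ be a completion of $G_\alpha$, and let $b\in Q'$ be the element to be treated. Choose a finite $G'\subseteq G_\alpha$ and a completion $S\subseteq Q^+$ of $G'$ containing $b$. Choose also a completion $S'\subseteq N$ of $G'$.

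By Lemmas~\ref{finite} and~\ref{regroup}, $S$ embeds over $\bigcup G'$ into a completion $R\supseteq S'$ of some $G'\cup F'$, where $F'$ consists of at most $\mu$ copies from $\mathcal P$. Move these copies into $F^*_\alpha$ by an automorphism over $S'$. Since $\tp(S/\bigcup G')\vdash\tp(S/E_\alpha)$, we can move $Q^+$ over $E_\alpha$ so that $S\subseteq R$. Put
\[U_{\alpha+1}=U_\alpha\cup F',\qquad G_{\alpha+1}=(G_\alpha\setminus G')\cup\{S'\}\cup F',\qquad p_{\alpha+1}=\tp(Q'/E_{\alpha+1}).\]
The models $S,R,Q^+$ form a system for $G_\alpha\cup F'$. So $Q^+R$ is l.a.\ over the union of that family, and hence $Q'$ is l.a.\ over $E_{\alpha+1}$.

Suppose the rank of $b$ does not drop at this step. We have $b\ind_{\bigcup G'}E_\alpha$, so it follows that $b\ind_{S'}\bigcup F'$. As $b\in R$ is l.a.\ over $S'\cup\bigcup F'$, Lemma~\ref{la}(3) and (4) give $b\in S'$.

Thus each time an element is treated, either its rank drops or it lands in $E_{\alpha+1}$. Ranks drop only finitely often. So $p_\mu$ is realized in $E_\mu\subseteq N$.
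\end{proof}

Write $M\leq N$ if $M\subseteq N$ and every type in $\theta$ variables over $\theta$ parameters from $M$ that is realized in $N$ is realized in $M$. This relation is transitive. In the terms of \cite{U}, $N$ keeps the promise to omit all the small types that $M$ omits. The next lemma shows that completions keep these promises.

\begin{lemma}\label{key}
Let $F=(M_i)$ be a family over $M$, with $M\leq M_i$ for all $i$. Let $Q$ be a completion of $F$, and let $S\subseteq Q$ be a completion of a subfamily $F_0$. Then $S\leq Q$.
\end{lemma}

\begin{proof}
Let $H$ be an elementary submodel of a large fragment of the universe, of size $\theta$, that contains the data and includes $\theta$ and any given $\theta$ elements of $Q$. It suffices to embed $Q\cap H$ into $S$ over $S\cap H$.

Put $P=M\cap H$, and $P_i=M_i\cap H$ for $i\in H$. By elementarity $(P_i)$ is a family over $P$, with completion $Q\cap H$, and $S\cap H$ is a completion of the subfamily coming from $F_0$. Also $(Q\cap H)\ind_PM$.

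Since $M\leq M_i$, we can successively realize nonforking extensions of the types $\tp(P_i/P)$ in $M$. This gives a family over $P$ inside $M$ that is $\theta$-full for $(P_i)$. Fix $S\cap H$, and send each $P_i$ not coming from $F_0$ to one of its copies in $M$. This map is elementary. Using the remaining copies as $F^*$, Lemma~\ref{descent} extends it to an embedding of $Q\cap H$ into $S$.
\end{proof}

\subsection{Higher Amalgamation}

Let $F=\{M_1,\dots,M_n\}$ be a family, with $n\geq2$. A \emph{boundary} for $F$ is the union $\partial$ of a system $(M_s)$ indexed by the proper subsets of $[n]=\{1,\dots,n\}$. As in Shelah's theory of excellence \cite{Sh87}, we gain a dimension by going up in cardinality. Here a counting argument suffices.

\begin{lemma}\label{cubes}
Let $F$ have $n\geq2$ members and size $\leq\mu$, and let $\partial$ be a boundary for $F$.
\begin{enumerate}
\item[(a)$_n$] Any two completions of $F$ containing $\partial$ are equivalent over $\partial$.
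\item[(b)$_n$] If $F_1$ is $\mu$-full for $F$, then any two completions of $F\cup F_1$ containing $\partial$ are isomorphic over $\partial\cup\bigcup F_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue for all $\mu$ at once. Statement (a)$_2$ is the copy property.

\emph{(a)$_n$ implies (b)$_n$.} Let $X$ and $Y$ be the two completions. Write $F_1$ as an increasing union of families $F^k$, for $k<\omega$, with $F^0=\emptyset$ and each $F^{k+1}\setminus F^k$ being $\mu$-full. Choose increasing completions $X_k\subseteq X$ of $F\cup F^k$ containing $\partial$. By minimality their union is $X$.

Let $Y_0\subseteq Y$ be a completion of $F$ containing $\partial$. By (a)$_n$, $X_0$ embeds over $\partial$ into a completion $R\supseteq Y_0$ of some $F\cup F'$. Place the copies in $F^1$. Lemma~\ref{descent}, applied to $\{Y_0\}\cup F'$, embeds $R$ into $Y$ over $Y_0$. So there is an embedding $g_0:X_0\to Y$ over $\partial$.

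Suppose $g_k:X_k\to Y$ is an embedding over $\partial\cup\bigcup F^k$. Its image is a completion of $F\cup F^k$, so it forms a family with $F_1\setminus F^k$. Apply Lemma~\ref{descent} to $\{g_k(X_k)\}\cup(F^{k+1}\setminus F^k)$, with $F^*=F_1\setminus F^{k+1}$. This extends $g_k$ to $g_{k+1}$. The union of the $g_k$ is onto $Y$ by minimality.

\emph{(b)$_n$ implies (a)$_{n+1}$.} Write $F=\{M_1,\dots,M_n,M_*\}$, and let $Q_0,Q_1\supseteq\partial$ be completions. Put $\kappa=2^\mu$. Let $K=\{M_*^k:k<\kappa\}$ consist of copies of $M_*$, chosen so that $F_0=\{M_1,\dots,M_n\}\cup K$ is a family. Choose automorphisms $h_k$ that fix $M_{[n]}$ pointwise and send $M_*$ to $M_*^k$.

The models $M_s$ for $s\subseteq[n]$, and $h_k(M_{s\cup\{*\}})$ for $s\subsetneq[n]$ and $k<\kappa$, form a system for $F_0$. By induction on $s\subsetneq[n]$, add to it completions $L_s$ of $\{M_i:i\in s\}\cup K$. By Lemma~\ref{glue}(1), $\mathcal L=\{L_{\{1\}},\dots,L_{\{n\}}\}$ is a family over $L_\emptyset$. The set $\partial_L=\bigcup_sL_s$ is a boundary for $\mathcal L$.

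For $\eta\in2^\kappa$, extend the system further by putting $h_k(Q_{\eta(k)})$ at the index $[n]\cup\{k\}$. Let $X_\eta$ be a completion of $F_0$ containing this system. It is also a completion of $\mathcal L$.

Let $\mathcal L_1$ be $\kappa$-full for $\mathcal L$ over $L_\emptyset$, and fix a completion $Y\supseteq\partial_L$ of $\mathcal L\cup\mathcal L_1$. Each $X_\eta$ extends to such a completion. So (b)$_n$, at the cardinal $\kappa$, gives embeddings $f_\eta:X_\eta\to Y$ over $\partial_L$.

There are only $\kappa^\mu=\kappa$ maps from $M_{[n]}$ to $Y$. So there are $\eta\neq\nu$ such that $f_\eta$ and $f_\nu$ agree on $M_{[n]}$. Say $\eta(k)=0$ and $\nu(k)=1$. Then $f_\eta h_k:Q_0\to Y$ and $f_\nu h_k:Q_1\to Y$ agree on $\partial$. They fix each $M_i$ and send $M_*$ to $M_*^k$.

It remains to see that $Y$ is a completion of a family over $M$ made of $F_0$ and copies of the $M_i$. Each member of $\mathcal L\cup\mathcal L_1$ is a completion of $K\cup\{M'\}$, where $M'$ is a copy of some $M_i$. These $M'$ are independent over $L_\emptyset$, and each is independent from $L_\emptyset$ over $M$. So together with $K$ they form a family over $M$. The members of $\mathcal L\cup\mathcal L_1$, with $L_\emptyset$, form a system for this family, so $Y$ is a completion of it. Pulling $Y$ back along an automorphism that extends $f_\eta h_k\rest\partial$ gives the equivalence.
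\end{proof}

\subsection{Amalgamation on a Club}\label{diamondsec}

Put $\lambda=\theta^+$, and assume from now on that $2^\theta=\lambda$ and $\Phi^*(\lambda)$ holds. We remove the spare copies from Lemma~\ref{cubes}(b). Claim 2 below follows the club amalgamation argument of \cite{U}, which in turn derives from \cite{Sh87}.

\begin{theorem}\label{unique}
Let $F=\{M_1,\dots,M_n\}$ be a family over $M$ of size $\leq\lambda$, with $M\leq M_i$ for all $i$. Let $\partial$ be a boundary for $F$. Then any two completions $Q,R$ of $F$ containing $\partial$ are isomorphic over $\partial$.
\end{theorem}

\begin{proof}
Let $F_1$ be $\lambda$-full for $F$, and put $E=\partial\cup\bigcup F_1$. An \emph{$E$-model} is a completion of $F\cup F_1$ containing $\partial$. By Lemma~\ref{cubes}, all $E$-models are isomorphic over $E$.

Call a set \emph{admissible} if it has size $\leq\theta$ and is l.a.\ over $E$. Call an admissible set $P$ a \emph{base} if any two admissible sets containing $P$ embed over $EP$ into a single admissible set.

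\medskip
\noindent\textbf{Claim 1.} If $Y$ is an $E$-model, $P\subseteq Y$ is a base, and $Z\supseteq P$ is admissible, then $Z$ embeds into $Y$ over $EP$.
\medskip

It suffices to build one $E$-model with this property. We build it as the union of a continuous chain $(W_\alpha:\alpha<\lambda)$ of admissible sets. By Lemma~\ref{la}(5) and $\lambda^\theta=\lambda$, each $W_\alpha$ gives rise to at most $\lambda$ pairs $(P,\tp(Z/EP))$, with $P\subseteq W_\alpha$ a base and $Z\supseteq P$ admissible. Treat each pair at some later stage $\beta$, by amalgamating $Z$ with $W_\beta$ over $EP$. At other stages add elements of $E$, or solutions of formulas taken from an $E$-model containing $W_\beta$. Every subset of the union of size $\theta$ lies in some $W_\alpha$, so Claim 1 follows.

\medskip
Take a continuous $\in$-chain $(H_\alpha:\alpha<\lambda)$ of elementary submodels of size $\theta$ that contain the data and include $\theta$. Write $X^\alpha=X\cap H_\alpha$. For a family $G$, write $G^\alpha$ for the traces on $H_\alpha$ of those members whose indices lie in $H_\alpha$.

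By elementarity, $F^\alpha\cup F_1^\alpha$ is a family over $M^\alpha$, and $F_1^\alpha$ is $\theta$-full for $F^\alpha$. Also $\partial^\alpha$ is a boundary for $F^\alpha$, and $Q^\alpha$ is a completion of $F^\alpha$ containing it. Moreover $E^\alpha\TV E$ and $\partial^\alpha\TV\partial\TV E$, and each trace of $Q$ or of a member of $F_1$ in $H_\alpha$ is independent from $M$ over $M^\alpha$.

An \emph{$\alpha$-model} is a completion of $F^\alpha\cup F_1^\alpha$ containing $\partial^\alpha$. Each $\alpha$-model is admissible, and elementary maps of it over $E^\alpha$ are elementary over $E$. Each admissible set lies in an $\alpha$-model for all large $\alpha$. The union of an increasing chain of $\alpha_\xi$-models, of length less than $\lambda$, is a $(\sup_\xi\alpha_\xi)$-model.

\medskip
\noindent\textbf{Claim 2.} $Q^\delta$ is a base for a club of $\delta$.
\medskip

Suppose the set $S$ of $\delta$ for which $Q^\delta$ is not a base is stationary. We first show that for $\delta\in S$, \emph{every} $\delta$-model $P$ has two admissible extensions that cannot be embedded over $E$ into one $E$-model by maps agreeing on $P$.

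By Lemma~\ref{cubes}(b) at the cardinal $\theta$, all $\delta$-models are isomorphic over $E$. So we may assume $Q^\delta\subseteq P$. Let $Z_0,Z_1$ witness that $Q^\delta$ is not a base. There is $F'\subseteq F_1$, with at most $\theta$ members, such that each $Z_i\cup\partial$ lies in a completion $W_i$ of $F\cup F'$. After an automorphism that fixes $Q$ pointwise and permutes the members of $F_1$, we may assume that no index of $F'$ lies in $H_\delta$.

Lemma~\ref{enlarge}, applied to the family $\{W_i\}\cup(F_1\setminus F')$, now gives
\[\textstyle Q^\delta\cup\bigcup F_1^\delta\TV W_i\cup\bigcup F_1.\]
Since $P$ is l.a.\ over the left side, it is l.a.\ over the right side, which is l.a.\ over $E$. So $PZ_0$ and $PZ_1$ are admissible, and they are the required extensions.

We can therefore build ordinals $\alpha_s<\lambda$ and $\alpha_s$-models $P_s$, for $s\in2^{<\lambda}$, such that:
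\begin{itemize}
\item along each branch the $P_s$ increase, the $\alpha_s$ increase strictly, and both are continuous;
\item if $s$ has length $\alpha_s\in S$, then $P_{s^\frown0}$ and $P_{s^\frown1}$ have no embeddings over $E$ into one $E$-model that agree on $P_s$.
\end{itemize}
Fix an $E$-model $Y$. The union along each branch $\eta\in2^\lambda$ is an $E$-model, so it has an isomorphism $f_\eta$ onto $Y$ over $E$. Let $h_\eta(\alpha)<\lambda$ code the pair $(\eta\rest\alpha,f_\eta\rest P_{\eta\rest\alpha})$. For limit $\delta$, set $c(h_\eta\rest\delta)=1$ if and only if $f_\eta\rest P_{\eta\rest\delta}$ extends to an embedding of $P_{(\eta\rest\delta)^\frown0}$ into $Y$ over $E$. This depends only on $h_\eta\rest\delta$. Let $c$ be zero elsewhere.

Let $\eta$ be the guessing function that $\Phi^*(\lambda)$ provides for $c$ and $S$. Choose a limit $\delta\in S$ with $\alpha_{\eta\rest\delta}=\delta$ and $c(h_\eta\rest\delta)=\eta(\delta)$. If $\eta(\delta)=0$, then $f_\eta$ itself shows that $c(h_\eta\rest\delta)=1$. If $\eta(\delta)=1$, then $f_\eta\rest P_{\eta\rest\delta}$ extends to both successors. Both cases are contradictory, which proves Claim 2.

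\medskip
Now let $Y$ be an $E$-model containing $R$. By Lemma~\ref{key}, $R\leq Y$. Along the club of Claim 2 we build increasing embeddings $g_\delta:Q^\delta\to R$ over $E$, taking unions at limits.

Suppose $g_\delta$ is given and $\delta'$ is the next point of the club. Since $g_\delta(Q^\delta)$ is a base, Claim 1 extends $g_\delta$ to an embedding of $Q^{\delta'}$ into $Y$ over $E$. The type of its image over $\partial^{\delta'}\cup g_\delta(Q^\delta)$ is realized in $R$, because $R\leq Y$. This gives $g_{\delta'}\supseteq g_\delta$ over $\partial^{\delta'}$, and hence over $E$. The first step is the same, starting from an embedding of $Q$ into $Y$ over $E$, which exists by the uniqueness of $E$-models.

The union of the $g_\delta$ embeds $Q$ into $R$ over $\partial$. It is onto by minimality.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

If $T$ is not superstable and shallow with NDOP, then alternative (1) holds with $\mu=2^{|T|}$, by Theorem~\ref{shelah}(1). If the copy property fails at some $\mu$ with $\theta\leq\mu<\beth_\omega(\theta)$, then (1) holds by Theorem~\ref{many}. So we may assume that $T$ is shallow and satisfies the hypotheses of this section.

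Call a tree \emph{rich} if its nodes have size $\leq\lambda$ and $M_{\eta^-}\leq M_\eta$ for every nonempty $\eta$.

\begin{lemma}\label{trees}
Any two completions of a rich tree are isomorphic over its union.
\end{lemma}

\begin{proof}
Inside the two completions choose systems $(Q_u)$ and $(Q_u')$ indexed by all finite subtrees. By minimality, their unions are the given completions. By induction on $|u|$ we show that $Q_v\leq Q_u$ for $v\subseteq u$, and we find compatible isomorphisms $f_u:Q_u\to Q_u'$ over $A_u$.

If $u$ is a chain, then $Q_u=Q_u'$ is its top node and there is nothing to do. Otherwise let $t_1,\dots,t_n$ be its leaves, and let $w$ be the rest of $u$. By Lemma~\ref{glue}(1), the models $Q_{w\cup\{t_i\}}$ form a family over $Q_w$. By induction $Q_w\leq Q_{w\cup\{t_i\}}$. The set $\bigcup_{v\subsetneq u}Q_v$ is a boundary for this family, and $Q_u$ is a completion containing it.

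Each proper subtree of $u$ omits a leaf, so Lemma~\ref{key} and transitivity give $Q_v\leq Q_u$. By Lemma~\ref{glue}(3), $\bigcup_{v\subsetneq u}f_v$ is elementary. Theorem~\ref{unique} extends it to $f_u$.
\end{proof}

The last lemma is the decomposition of \cite{SB}, with the nodes chosen rich.

\begin{lemma}\label{decomp}
Every model $N$ is a completion of a rich tree of foundation rank at most $\Dp(T)+1$.
\end{lemma}

\begin{proof}
We define models $M_\eta\subseteq N_\eta$, starting with $N_\emptyset=N$. Given $N_\eta$, use $\lambda^\theta=\lambda$ to choose $M_\eta\leq N_\eta$ of size $\leq\lambda$, containing $M_{\eta^-}a_\eta$ if $\eta\neq\emptyset$. Note that $\leq$ implies $\na$. Let $(a_\nu)$ be a maximal $M_\eta$-independent set of realizations in $N_\eta$ of regular types over $M_\eta$, indexed by the successors $\nu$ of $\eta$. Let $N_\nu\supseteq M_\eta a_\nu$ be a maximal subset of $N_\eta$ dominated by $a_\nu$ over $M_\eta$. By Theorem~\ref{sb}(2), $N_\nu$ is a model and $N_\nu\na N_\eta$. The $N_\nu$ form a family over $M_\eta$, so $(M_\eta)$ is a rich tree.

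We check that $N_\eta$ is a completion of $(N_\nu)$. Otherwise take a completion $Q\subsetneq N_\eta$ and a regular $p\in S(Q)$ realized in $N_\eta$. If $p$ is nonorthogonal to $M_\eta$, then Theorem~\ref{sb}(3) contradicts the maximality of $(a_\nu)$. So $p$ is orthogonal to $M_\eta$, and by Theorem~\ref{compl}(4) it is nonorthogonal to some $N_\nu$. Theorem~\ref{sb}(3) then gives $c\in N_\eta$ with $\tp(c/N_\nu)$ regular and orthogonal to $M_\eta$. Thus $N_\nu c$ is dominated by $a_\nu$ over $M_\eta$, contradicting the maximality of $N_\nu$.

Every regular type over $M_\nu$ realized in $N_\nu$ is orthogonal to $M_\eta$. Otherwise Theorem~\ref{sb}(3) would give an element of $N_\nu\setminus M_\eta$ independent from $a_\nu$ over $M_\eta$. By Theorem~\ref{shelah}(3), depths decrease along the tree, so it is well-founded of rank at most $\Dp(T)+1$.

Finally we show, by induction on rank, that $N_\eta$ is l.a.\ over the union $B_\eta$ of the nodes at or above $\eta$. For the successors $\nu$ of $\eta$, independence over $M_\eta$ gives $B_\nu\TV B_\nu\cup\bigcup_{\nu'\neq\nu}N_{\nu'}$. By Lemma~\ref{la}(1) and (2), $\bigcup_\nu N_\nu$ is l.a.\ over $B_\eta$. Hence so is $N_\eta$.
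\end{proof}

Let $N$ and its tree be as in Lemma~\ref{decomp}. By Theorem~\ref{compl}, $N$ is minimal over the tree, and every model containing the tree contains a completion of it. By Lemma~\ref{trees} that completion is isomorphic to $N$ over the tree. So $N$ is prime over the tree, and is determined by its isomorphism type.

It remains to count the trees that arise from models of size $\aleph_\alpha$. Let $t_\beta$ be the supremum, over models $M$ of size $\leq\lambda$, of the number of isomorphism types over $M$ of such trees of rank $\leq\beta$ whose root contains $M$. There are at most $2^\lambda$ choices for the root. Each type of tree above a successor of the root occurs with one of at most $|\alpha|+\lambda$ multiplicities. So
\[t_\beta\leq2^\lambda\cdot(|\alpha|+\lambda)^{\sum_{\beta'<\beta}t_{\beta'}},\]
and by induction $t_\beta\leq\beth_{\beta+1}(|\alpha|+\lambda)$. Taking $\beta=\Dp(T)+1$ gives alternative (2). This completes the proof of Theorem~\ref{main}.

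\end{document}
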